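\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Remark}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\Eis}{\mathcal E}
\newcommand{\sH}{\mathsf H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\hg}{\hat{\mathfrak g}}
\newcommand{\hu}{\hat{\mathfrak u}}
\newcommand{\hm}{\hat{\mathfrak m}}
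\newcommand{\bu}{\bar{\mathfrak u}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\vir}{\operatorname{vir}}

\title[The Degenerate Residual Spectrum of Quasi-Split Groups]{The Degenerate Residual Spectrum of Quasi-Split Groups Associated to Maximal Parabolic Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Segal computed the residues of the degenerate Eisenstein series attached to the Heisenberg parabolic subgroup of a quasi-split form of $Spin_8$. We treat every maximal parabolic subgroup of every quasi-split simply connected simple group over a number field, with any character and any ramification at the finite places. We bound the order of each pole in the right half-plane, and show that the bound is attained unless a Hecke $L$-function has a real zero in the critical strip. We decompose the square-integrable residues by a multiplicity formula which involves Arthur's sign character. At the Archimedean places we work in general with lowest $K$-types; this loses nothing in Segal's setting.
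\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Seg18} and \cite{Seg19}, Segal studied the degenerate Eisenstein series attached to the Heisenberg parabolic subgroup of a quasi-split form $H_E$ of $Spin_8$. He found its poles in $\Real s>0$ and decomposed the square-integrable residues. Whether a tensor product of local quotients occurs depends on the number of places where it is ramified. In some cases the condition is one of parity, and in one case it is that this number differs from $1$.

Other groups have been treated one family at a time. See \cite{KR} for the Siegel parabolic, \cite{HM} for $GL_n$, \cite{HSa} for parabolics attached to Jordan algebras, \cite{Hal} for $F_4$ with the trivial character, and \cite{HS} for split $E_6$, $E_7$ and $E_8$. The last work relies on computer calculations, does not address the Archimedean structure, and leaves some residues for $E_8$ undetermined. The uniform results known to us concern the spherical vector, with trivial character, on a split group. In that setting Hegde \cite{Heg24} gave a formula for the poles, and Kazhdan and Okounkov \cite{KO} decomposed the Borel Eisenstein spectrum; see also \cite{Heg26}.

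In this paper $G$ is any quasi-split, simply connected, absolutely almost simple group over a number field $F$, $P=MU$ is any maximal parabolic subgroup, and $\chi$ is any unitary automorphic character of $M$. Under the Weil group $\cW_F$, acting through the parameter of $\chi$, and the principal $SL_2$ of $\hat M$, the dual nilradical decomposes as
\begin{equation}\label{eq:strings}
\hu=\bigoplus_{j\ge1,\ l\ge0}\sigma_{j,l}\otimes\operatorname{Sym}^l\C^2,
\end{equation}
where $j$ is the level in $\hu$. For $s_0>0$ put
\begin{equation}\label{eq:d}
d=\sum_{js_0=1+l/2}\dim\sigma_{j,l}^{\cW_F},\qquad d_0=\sum_{js_0=l/2}\dim\sigma_{j,l}^{\cW_F}.
\end{equation}
The main results are Theorems \ref{thm:poles} and \ref{thm:main}. For sections which are arbitrary at the finite places, and restricted at infinity as explained below, they say the following.
\begin{itemize}
\item The pole at $s_0$ has order at most $d$. If certain Hecke $L$-values in the interval $(0,1)$ are non-zero, the order is exactly $d$, and the residue is square-integrable if and only if $d=d_0+1$.
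\item If $d=d_0+1$, we determine the coefficient of $(s-s_0)^{-d}$ with no hypothesis on $L$-values. There is an Arthur parameter $\psi$, with component groups $S\to S_v$, and there are subgroups $S_{P,v}\subset S_v$. The coefficient vanishes if one of an explicit list of central $L$-values does. Otherwise its constituents are indexed by irreducible representations $\eta_v$ of the $S_v$, and the multiplicity is the dimension of the projection of $\bigotimes_v\eta_v^{S_{P,v}}$ to the subspace on which $S$ acts by Arthur's sign character $\epsilon_\psi$.
\end{itemize}
Segal's conditions are special cases of this formula. For split $Spin_8$ it also corrects the parity condition stated in the arXiv version of \cite{Seg19}; see Remark \ref{rem:parity}.

One would like both theorems for all $K_\infty$-types, and we do not prove this. Theorem \ref{thm:poles} holds for the lowest $K_\infty$-types, and for all $K_\infty$-types under a condition on $\chi_\infty$ and $s_0$ (Definition \ref{def:adm}). Theorem \ref{thm:main} describes the part of the residue generated by lowest $K_\infty$-types. For Segal's series the condition always holds, and this part is the whole square-integrable residue. Of the residues which are not square-integrable we determine only the exponents.

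The idea of reading the $L$-factors in the constant term as characteristic classes on the dual side is due to Kazhdan and Okounkov \cite{KO}, and Hegde \cite{Heg26} used it to prove square-integrability of spherical residues. The obstacle in the ramified case is that each ramified place contributes intertwining operators with poles of their own. We show that these operators, taken together over the Weyl group, form an equivariant cohomology class on a Springer fiber. Classes can be multiplied, so any number of places can be handled at once. The geometry we use is that of \cite{KL} and \cite{CG}.

The sections are as follows.
\begin{itemize}
\item Section \ref{sec:back} fixes notation and lists the results we quote.
\item Section \ref{sec:geom} studies the relevant Springer fibers.
\item Section \ref{sec:local} contains the local results.
\item Section \ref{sec:poles} computes the leading Laurent coefficient and the order of the pole.
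\item Section \ref{sec:L2} decomposes the square-integrable residues.
\item Section \ref{sec:D4} specializes to $H_E$.
\end{itemize}

\section{Background Theory}\label{sec:back}

\subsection{Notation}
Fix a Borel subgroup $B\supset T$ of $G$, and a maximal compact subgroup $K=\prod K_v$ with $G(\A)=B(\A)K$. Let $W$ be the relative Weyl group, $\Delta$ the set of simple roots, $w_\alpha$ the simple reflections, and $\fa^*=X^*(T)_F\otimes\mathbb R$. The dual group $\hat G$ is adjoint and pinned. The group $\hat A=\hat T^{\cW_F}$ is a torus with Lie algebra $\fa^*_\C$, and we write $\hg_\beta$ for its weight spaces. The Killing form is denoted by $\kappa$.

An automorphic character $y$ of $T$ has the form $\mu|\cdot|^{\Real y}$ with $\mu$ unitary and $\Real y\in\fa^*$. The parameter of $\mu$ makes each $\hg_\beta$ a representation of $\cW_F$. With completed $L$-functions, put
\[
\Lambda(\mu|\cdot|^\lambda)=\prod_{\beta>0}L\bigl(1+\beta(\lambda),\hg_\beta\bigr),\qquad\lambda\in\fa^*_\C .
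\]
We write $I_B(y)$ for the normalized principal series. A \emph{germ at $y$} is a germ at $\Real y$ of a holomorphic function of $\lambda$. The same notation is used over $F_v$, with a subscript $v$ when needed. Note that $W\subset W_v$.

\subsection{Degenerate Eisenstein Series}
Let $\varpi$ be the dominant generator of $X^*(M)_F$. It is also a cocharacter of $\hat G$, and we put $\TT=\varpi(\C^\times)$. Let $\chi$ be a unitary automorphic character of $M/M^{der}$, with parameter $\phi:\cW_F\to Z(\hat M)\rtimes\cW_F$. Put
\[
I(\chi,s)=\Ind_P^G\chi|\varpi|^s\subset I_B(\theta(s)),\qquad\theta(s)=\chi|\cdot|^{\lambda(s)},\qquad\lambda(s)=s\varpi-\rho_M .
\]
Sections $f=f_s$ are $K$-finite and holomorphic. Let $W^M=\{w\in W\mid w\Delta_M>0\}$. The Eisenstein series $\Eis(f,s,g)=\sum_{\gamma\in P(F)\backslash G(F)}f_s(\gamma g)$ has the constant term
\[
\Eis_{CT}(f,s,g)=\sum_{w\in W^M}M(w,\theta(s))f_s(g)
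\]
along $B$. We use two facts from \cite[I.4.10, I.4.11]{MW}. The series and its constant term have the same poles, and a Laurent coefficient is determined by its constant term. It is square-integrable if and only if the real parts of its exponents lie in the open cone $\mathcal C$ of negative combinations of the simple roots.

Twisting $\chi$, we may assume that the point $s_0$ under study is real. We fix $s_0>0$ and put
\[
t=s-s_0,\qquad\lambda_0=\lambda(s_0),\qquad\theta_0=\theta(s_0).
\]
Let $\hg[a]$ be the $a$-eigenspace of $\lambda_0$; we call $a$ the degree. The degrees in $\hm$ are integers. Let $e_M\in\hm[-1]$ be the principal nilpotent element of the pinning, and $f_M\in\hm[1]$ the opposite member of its $\mathfrak{sl}_2$-triple. Both are fixed by $\phi$. Let $\bu$ be the nilradical opposite to $\hu$.

The summand $(j,l)$ of \eqref{eq:strings} occupies the degrees from $js_0-l/2$ to $js_0+l/2$. Put $\sigma[a]=\bigoplus_{js_0-l/2=a}\sigma_{j,l}$. Since $s_0>0$,
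\begin{equation}\label{eq:lef}
\begin{aligned}
&\ad e_M:\hu[a]\to\hu[a-1]\ \text{ is onto, with kernel }\sigma[a],&&\text{for }a\le1,\\
&\ad e_M:\bu[a]\to\bu[a-1]\ \text{ is injective}&&\text{for }a\ge0.
\end{aligned}
\end{equation}
Writing $\fu_a=\hu[a]^{\cW_F}$, we get $d=\dim\fu_1-\dim\fu_0$ and $d_0=\dim\fu_0-\dim\fu_{-1}$.

\subsection{Normalized Intertwining Operators}
Fix a generic automorphic character of the unipotent radical of $B$, and let $\Omega_v(y)$ be the associated Jacquet functional on $I_{B,v}(y)$. For $w\in W_v$, let $N_v(w,y)$ be the multiple of the standard operator $M_v(w,y)$ for which
\[
\Lambda_v(wy)\,\Omega_v(wy)\circ N_v(w,y)=\Lambda_v(y)\,\Omega_v(y).
\]
By uniqueness of Whittaker functionals, $N_v(w'w,y)=N_v(w',wy)N_v(w,y)$ for all $w,w'$. By the Casselman--Shalika formula \cite{CS80}, $N_v$ preserves the normalized spherical vector for almost all $v$. The functional equation of Eisenstein series then gives
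\begin{equation}\label{eq:global}
M(w,y)=\frac{\Lambda(wy)}{\Lambda(y)}\bigotimes_vN_v(w,y).
\end{equation}

For a simple root $\alpha$, let $\Phi_\alpha$ be the set of positive weights $\beta$ in the dual of the corresponding rank one Levi subgroup $M_\alpha$. The derived group of $M_\alpha$ is a restriction of scalars of $SL_2$ or $SU_3$. Hence, for a character $y$, the space of Weil group invariants in $\bigoplus_{\beta\in\Phi_\alpha}\hg_\beta$ has dimension at most one. Suppose that it is non-zero, of weight $\hat\alpha$. We then say that $(\alpha,y)$ has \emph{type $0$} if $\hat\alpha(\Real y)=0$, and \emph{type $-1$} if $\hat\alpha(\Real y)=-1$. In all other cases we call $(\alpha,y)$ \emph{ordinary}.

We quote the following rank one facts \cite{Sha90,KS,Win,Key,CS98}.
\begin{itemize}
\item[(N1)] The operator $\prod_{\beta\in\Phi_\alpha}L_v(\beta(\lambda),\hg_\beta)^{-1}M_v(w_\alpha,\mu|\cdot|^\lambda)$ is entire. Its product with $\prod_{\beta\in\Phi_\alpha}L_v(1+\beta(\lambda),\hg_\beta)$ equals $N_v(w_\alpha,\mu|\cdot|^\lambda)$, up to a nowhere vanishing entire function.
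\item[(N2)] In type $0$ we have $w_\alpha y=y$, and $N_v(w_\alpha,\cdot)$ is a scalar on the hyperplane $\hat\alpha=0$. By our normalization the scalar is $1$.
\end{itemize}

\subsection{Lowest $K$-types}
Let $v$ be Archimedean. We recall from \cite{Vog} that the lowest $K_v$-types of $I_{B,v}(\mu|\cdot|^\lambda)$ occur with multiplicity one. If $\Real\lambda$ is strictly dominant, they survive in the Langlands quotient. If $\lambda=0$, each irreducible summand contains one of them.

\begin{Lem}\label{lem:lkt}
On a lowest $K_v$-type $\tau$, every $N_v(w,\mu|\cdot|^\lambda)$ is holomorphic and invertible for all $\lambda$. In particular, each lowest $K_v$-type of $I_{B,v}(\theta(s))$ occurs in $I_v(\chi,s)$.
\end{Lem}
\begin{proof}
For strictly dominant $\Real\lambda$, the longest operator is non-zero on $\tau$ and factors through $N_v(w_\alpha)$. So $N_v(w_\alpha)$ is holomorphic and non-zero on $\tau$ wherever $\Real\langle\lambda,\alpha^\vee\rangle>0$. It is holomorphic where this real part is $0$, by (N1). The relation $N_v(w_\alpha)N_v(w_\alpha)=1$ gives the first claim. The second follows because $I_v(\chi,s)$ is the image of the operator attached to the longest element of the Weyl group of $M$.
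\end{proof}

\begin{Def}\label{def:adm}
At a finite place every section is \emph{admissible}. At an Archimedean place, $f_v$ is \emph{admissible} if one of the following holds:
\begin{itemize}
\item[(a)] $f_v$ lies in a lowest $K_v$-type of $I_{B,v}(\theta(s))$;
\item[(b)] for every $a<-1$, the factor $L_v(\,\cdot\,,\hu[a])$ has no pole at $1+a$.
\end{itemize}
A global section is admissible if it is a sum of tensor products of admissible local sections.
\end{Def}
Condition (b) does not involve $f_v$. It holds for every $\chi$ if all the degrees in $\hu$ exceed $-3/2$.

\section{Springer Fibers Associated to the Degenerate Eisenstein Series}\label{sec:geom}

In this section the base field $k$ is $F$ or $F_v$, and the Weil group $\cW_k$ acts through $\phi$. Over $F_v$ the subgroup $P$ need not be maximal; this matters only in Lemma \ref{lem:dist}, which is global. Cohomology has complex coefficients.

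\subsection{The Varieties}
Let $G_0$ be the centralizer of $\phi$ and $\lambda_0$ in $\hat G$. It is reductive, possibly disconnected, with maximal torus $\hat A$ and Lie algebra $\fg_0=\hg[0]^{\cW_k}$. It acts with finitely many orbits on $V=\hg[-1]^{\cW_k}$.

Let $\cB$ be the variety of Borel subalgebras of $\hg$ which are stable under $\phi$ and contain $\lambda_0$. Each of its components is a flag variety of $G_0^\circ$. Its $\hat A$-fixed points are the $\fb_w=w^{-1}\hat\fb$ with $w\in W$. An element of $W$ has a representative in $G_0$ exactly when it fixes $\theta_0$. Hence
\[
\cB=\bigsqcup_{y\in W\theta_0}\cB^y,\qquad\cB^y=G_0\cdot\fb_w\quad\text{for any $w$ with }w\theta_0=y .
\]
Put $V_\fb=V\cap\fb$, and let $\widetilde V=\{(X,\fb)\mid X\in V_\fb\}$. This is smooth and projective over $V$. Its fiber over $X$ is denoted by $\cB_X=\bigsqcup_y\cB^y_X$. The global objects $G_0$, $V$ and $\cB$ are contained in the local ones.

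The torus $\TT$ acts on $\cB_{e_M}$. A Borel subalgebra of $\hm$ containing $e_M$ is the standard one, so the fixed points are the $\fb_w$ with $w\in W^M$. We identify $H^*_\TT(pt)$ with $\C[t]$. Let $\cO$ be the ring of convergent power series in $t$, and put
\[
\sH=H^*_\TT(\cB_{e_M})\otimes_{\C[t]}\cO .
\]
Through the Chern classes of the tautological line bundles, a germ $p$ at $y$ gives a class on $\cB^y$. Its value at $\fb_w$ is $p(w\lambda(s))$, and its image in ordinary cohomology is $G_0$-invariant.

\subsection{A Criterion for Integrality}
For a simple root $\alpha$ we define maps $\partial_\alpha:H^*(\cB_X^{w_\alpha y})\to H^*(\cB^y_X)$. Given $\fb\in\cB^y$, consider the members of $\cB$ which lie in the parabolic subalgebra of type $\alpha$ containing $\fb$.
\begin{itemize}
\item In type $0$ they form a projective line in $\cB^y$, along which $V_\fb$ is constant. Then $\partial_\alpha$ is push-forward followed by pull-back along this fibration.
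\item Otherwise there is just one besides $\fb$, say $\fb'$, and $\fb\mapsto\fb'$ identifies $\cB^y$ with $\cB^{w_\alpha y}$. In type $-1$, $V_{\fb'}$ is a hyperplane in $V_\fb$, and $\partial_\alpha$ is the Gysin map. In the ordinary case $V_\fb\subset V_{\fb'}$, and $\partial_\alpha$ is restriction.
\end{itemize}
These maps come from $G_0$-equivariant endomorphisms of the direct image $\mathcal F$ on $V$ of the constant sheaf of $\widetilde V$. So they are defined equivariantly and over any subvariety of $V$, compatibly with restriction. On the fixed points of $\cB_{e_M}$ they are given, with a suitable choice of signs, by
\begin{equation}\label{eq:partial}
(\partial_\alpha n)_w=
\begin{cases}
(n_w-n_{w_\alpha w})/\hat\alpha(w\lambda(s))&\text{in type }0,\\
(\hat\alpha(w\lambda(s))+1)\,n_{w_\alpha w}&\text{in type }-1,\\
n_{w_\alpha w}&\text{in the ordinary case.}
\end{cases}
\end{equation}
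It may happen that $w\in W^M$ and $w_\alpha w\notin W^M$. Then $w^{-1}\alpha\in\Delta_M$, the type is $-1$, $\hat\alpha(w\lambda(s))+1$ vanishes identically, and the right side is $0$.

For each $w\in W^M$ fix a reduced expression $w=w_{\alpha_m}\cdots w_{\alpha_1}$. For a tuple $n=(n_u)_{u\in W^M}$ of meromorphic germs in $t$, use \eqref{eq:partial} to define
\[
\ell_w(n)=(\partial_{\alpha_1}\cdots\partial_{\alpha_m}n)_1 .
\]
The step $i$ concerns the pair $(\alpha_i,w_{\alpha_{i-1}}\cdots w_{\alpha_1}\theta_0)$, and the weights it crosses are weights of $\hu$. Let $c(w)$ be the number of steps of type $0$ minus the number of steps of type $-1$. Fix a total order $\prec$ refining the Bruhat order.

The next lemma is a form of the induction theorem of \cite{KL}. The paving is of the kind used in \cite{DLP}.

\begin{Lem}\label{lem:crit}
Restriction to the fixed points embeds $\sH$ in $\bigoplus_{w\in W^M}\cO$. It has a basis $n^{(w)}$ with $n^{(w)}_w=t^{c(w)}$ and $n^{(w)}_u=0$ for $u\prec w$. A tuple $n$ lies in $\sH$ if and only if $\ell_w(n)\in\cO$ for all $w\in W^M$.
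\end{Lem}
\begin{proof}
Let $U_0=\exp\fu_0$. Under $\TT$, every point of $\cB_{e_M}$ flows to some $\fb_w$. The attracting set of $\fb_w$ is $C_w=U_0\fb_w\cap\cB_{e_M}$, and it lies in the Bruhat cell of $\fb_w$.

For $u\in U_0$ we have $e_M-ue_M\in\fu_{-1}$. Thus $C_w$ is the zero locus of a section, over $U_0\fb_w$, of the bundle $\fu_{-1}/(\fu_{-1}\cap\fb)$. By \eqref{eq:lef}, the differential of this section at $\fb_w$ is onto. As $\TT$ contracts $C_w$ to $\fb_w$, it follows that $C_w$ is an affine space of dimension
\[
\dim\fu_0/(\fu_0\cap\fb_w)-\dim\fu_{-1}/(\fu_{-1}\cap\fb_w)=c(w).
\]
This paving gives the first two claims.

The functionals $\ell_w$ map $\sH$ to $\cO$. By \eqref{eq:partial}, $\ell_w(n)$ is a non-zero multiple of $t^{-c(w)}n_w$ plus a combination of the $n_u$ with $u\prec w$. So the matrix $\ell_w(n^{(u)})$ is triangular and invertible over $\cO$.
\end{proof}

\subsection{Specialization to the Open Orbit}
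Let $Y=e_M+V^{f_M}$. This is a transversal slice at $e_M$, it lies in $e_M+\bu$, and $\TT$ contracts it to $e_M$. Hence $G_0\times Y\to V$ is smooth. The preimage $\widetilde Y$ of $Y$ in $\widetilde V$ is smooth and has the same cohomology as $\cB_{e_M}$. For $e\in Y$ we obtain a ring homomorphism
\[
\spe:\sH\longrightarrow\sH/t\sH=H^*(\widetilde Y)\longrightarrow H^*(\cB_e).
\]

Let $O\subset V$ be the open orbit and take $e\in Y\cap O$. Then $\cB_e$ is smooth and projective. Define
\[
Z=\operatorname{Stab}_{G_0}(e),\qquad S=\pi_0(Z),\qquad S_P=\text{the image of }\pi_1(Y\cap O,e)\text{ in }S .
\]
Let $w_1$ be the longest element of $W^M$, and put $x_0=\fb_{w_1}$ and $x=w_1\theta_0$. Since $x_0$ contains $e_M$ and $\bu$, it lies in $\cB^x_e$. Let $\cH$ be the algebra of operators generated by the $\partial_\alpha$, the Chern classes, and the projections to the $\cB^y$.

\begin{Lem}\label{lem:open}
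\begin{enumerate}
\item $S$ permutes the components of each non-empty $\cB^y_e$ transitively. The stabilizer of the component of $x_0$ is $S_P$.
\item The image of $\spe$ is $H^*(\cB_e)^{S_P}$.
\item The image of $\cH$ in $\End H^*(\cB_e)$ is $\End_SH^*(\cB_e)$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Let $\fb\in\cB^y_e$. Its stabilizer $B_0$ in $G_0$ is connected, and
\[
G_0\times^Z\cB^y_e=G_0\times^{B_0}(V_\fb\cap O).
\]
As $V_\fb\cap O$ is connected, $S$ acts transitively on components. The stabilizer of the component of $\fb$ is the image of $\pi_1(V_\fb\cap O,e)$.

Now take $\fb=x_0$. Then $B_0=\hat A\bar U_0$ with $\bar U_0=\exp(\fg_0\cap\bu)$, and $V_\fb=(V\cap\hm)\oplus(V\cap\bu)$. By \eqref{eq:lef} and contraction, the action map $\bar U_0\times Y\to e_M+(V\cap\bu)$ is an isomorphism. The $\hat A$-orbit of $e_M$ is open in $V\cap\hm$, and the stabilizer is connected because $\hat G$ is adjoint. So $B_0\times(Y\cap O)\to V_\fb\cap O$ is a fibration with connected fibers over a dense open subset, and it is onto on fundamental groups. Loops in $B_0$ have trivial image in $S$, so the stabilizer is $S_P$.

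(2) This is the global invariant cycle theorem \cite[4.1.1]{Del71} for the smooth variety $\widetilde Y$ and the family over $Y\cap O$.

(3) We argue as in \cite[7.6, 8.6]{CG}. The algebra $\operatorname{Ext}^*_{G_0}(\mathcal F,\mathcal F)$ is the equivariant Borel--Moore homology of $\widetilde V\times_V\widetilde V$. This variety is stratified by vector bundles over the $G_0$-orbits in $\cB\times\cB$. There is one such orbit for each $y$ and each relative position $w\in W$, and its stabilizer is connected solvable with maximal torus $\hat A$. The product of the $\partial_\alpha$ along a reduced word for $w$ is supported on the strata $\le w$. On the stratum $w$ it restricts, up to sign, to the fundamental class. Hence the generators of $\cH$ generate the Ext-algebra.

By the decomposition theorem, the intermediate extension of $\mathcal F|_O$ is a direct summand of $\mathcal F$. So every $S$-endomorphism of the stalk $H^*(\cB_e)$ comes from the Ext-algebra.
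\end{proof}

\begin{Lem}\label{lem:dist}
Let $k=F$. Then $\dim Z=1+d_0-d$. The group $Z$ is finite if and only if $\Real y\in\mathcal C$ for every $y$ with $\cB^y_e\ne\emptyset$. In that case $\lambda_0=-h/2$ for a $\phi$-fixed $\mathfrak{sl}_2$-triple $(e,h,f)$, and $S=Z$ is the centralizer of the resulting Arthur parameter $\psi:\cW_F\times SL_2(\C)\to{}^LG$.
\end{Lem}
\begin{proof}
We have $\dim\fg_0=\dim\hat A+2\dim\fu_0$ and $\dim V=\dim\hat A-1+\dim\fu_1+\dim\fu_{-1}$. Subtracting gives $\dim Z$. Choose a $\phi$-fixed triple with $h\in\fg_0$ and $f\in\hg[1]$. The element $\nu=\lambda_0+h/2$ of $\fg_0$ centralizes it.

Suppose that $Z$ is finite. Then $\nu=0$, which gives the last assertion. Let $\fb\in\cB^y_e$, and let $\fu'$ be the nilradical of a maximal proper $\phi$-stable parabolic subalgebra containing $\fb$. The corresponding coordinate of $\Real y$ is a positive multiple of $-\operatorname{tr}(h\mid\fu')$. As $\fu'$ is stable under $e$ and $h$, the trace is non-negative, and it vanishes only if $\fu'$ is also stable under $f$. In that case $\psi$ would lie in a proper parabolic subgroup, hence in a Levi subgroup of it, and $Z$ would contain a torus. So $\Real y\in\mathcal C$. (Hegde \cite{Heg26} uses the same argument in the spherical case.)

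Suppose that $Z$ is infinite. If $\nu=0$, then $Z$ is reductive, and we replace $\nu$ by a non-zero cocharacter of $Z$. In either case $\nu\ne0$, $\kappa(\nu,h)=0$ and $\kappa(\nu,\lambda_0)\ge0$. After conjugating by $G_0$ we may assume that $\nu,h\in\fa^*$. Order the weights by $\nu$, then by $h$, then by a regular element. This gives some $\fb_w\ni e$ with $w\nu$ dominant. Then $w\lambda_0\notin\mathcal C$.
\end{proof}

\section{Local Degenerate Principal Series}\label{sec:local}

In this section $k=F_v$, and we drop the subscript $v$. For a section $f$ of $I(\chi,s)$, put
\[
n(f)=\bigl(N(w,\theta(s))f_s\bigr)_{w\in W^M}.
\]
This is a function on $G(k)$ whose values are tuples of meromorphic germs in $t$.

Fix $e\in Y$. Let $a\in T(k)$ act on $H^*(\cB^y_e)$ through the germ $\lambda\mapsto\mu(a)|a|^\lambda$, where $\mu$ is the unitary part of $y$. Put $\mathbb I=\Ind_B^GH^*(\cB_e)$. Restriction to the point $x_0$ gives a map $\ev:\mathbb I\to I_B(x)$. Whenever $n(f)$ has values in $\sH$, we put
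\[
\rho(f)=\spe\circ\, n(f)\in\mathbb I .
\]

\begin{Thm}\label{thm:local}
\begin{enumerate}
\item If $f$ is admissible, then $n(f)$ has values in $\sH$.
\item If $v$ is finite, then $f\mapsto n(f)(1)$ maps onto $\sH$.
\item Let $v$ be Archimedean and $\tau$ a lowest $K$-type. For $f$ in $\tau$, the $y$-component of $\rho(f)$ is $n^y_\tau\otimes\iota_y(f_{s_0})$. Here $\iota_y$ is an isomorphism onto the $\tau$-part of $I_B(y)$, and $n_\tau^y$ is the restriction of an invertible class on $\cB^y$ on which $\pi_0(G_0)$ acts by a character $\eta_\tau$ independent of $y$. For some $\tau$ we have $\eta_\tau=1$.
\item Let $v$ be finite and $e\in O$. Let $\Pi\subset\mathbb I$ be the span of the $S$-translates of the image of $\rho$. Then
\[
\Pi=\bigoplus_\eta\eta\otimes\pi(\eta),
\]
where $\eta$ runs over the irreducible representations of $S$ with $\eta^{S_P}\neq0$, and the $\pi(\eta)$ are pairwise inequivalent irreducible representations of $G(k)$. The map $\rho$ sends $I(\chi,s_0)$ onto $\Pi^{S_P}$, and $\ev$ is injective on $\Pi^{S_P}$.
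\end{enumerate}
\end{Thm}

By (1), the operators $N(w,\theta(s))$ are holomorphic at $s_0$ on admissible sections. Since $\ev\circ\rho=N(w_1,\theta_0)$, part (4) says that the image of this operator on $I(\chi,s_0)$ is $\bigoplus_\eta\eta^{S_P}\otimes\pi(\eta)$. We prove the four parts in turn.

\subsection{The Intertwining Operators as a Cohomology Class}
Write $n=n(f)$. We view principal series as spaces of functions on $K$, and work in a finite sum of $K$-types containing $f$. For an operator-valued meromorphic function $\Psi(\lambda)$ near $\Real y$, let $\Psi n$ be the tuple $\Psi(w\lambda(s))n_w$, indexed by the $w$ with $w\theta_0=y$.

Let $\Psi'$ be holomorphic at $w_\alpha y$. We claim that on the $y$-component
\begin{equation}\label{eq:rel}
\partial_\alpha(\Psi'n)=\Psi n,
\end{equation}
where, writing $N_\alpha=N(w_\alpha,\mu|\cdot|^\lambda)$,
\begin{equation}\label{eq:Psi}
\Psi(\lambda)=
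\begin{cases}
\bigl(\Psi'(\lambda)-\Psi'(w_\alpha\lambda)N_\alpha\bigr)/\hat\alpha(\lambda)&\text{in type }0,\\
(\hat\alpha(\lambda)+1)\,\Psi'(w_\alpha\lambda)N_\alpha&\text{in type }-1,\\
\Psi'(w_\alpha\lambda)N_\alpha&\text{in the ordinary case.}
\end{cases}
\end{equation}
By (N1) and (N2), $\Psi$ is holomorphic at $y$ if $v$ is finite. The same holds for Archimedean $v$ if $f$ lies in a lowest $K$-type, by Lemma \ref{lem:lkt}. It also holds if no factor $L(\,\cdot\,,\hg_\beta)$ with $\beta\in\Phi_\alpha$ has a pole at a negative point $1+\beta(\Real y)$. We use \eqref{eq:rel} only in these cases.

If $w_\alpha w\in W^M$, the $w$-component of \eqref{eq:rel} follows from \eqref{eq:partial} and $n_{w_\alpha w}=N_\alpha n_w$. Otherwise $w_\alpha w=ww_\gamma$ with $\gamma\in\Delta_M$, and we must show that the residue of $N_\alpha$ on $\hat\alpha=-1$ kills $n_w$. The vector $f_s$ lies in the image of $N(w_\gamma,w_\gamma\theta(s))$. So for generic $s$, the vector $n_w$ lies in the image of the operator for $w_\alpha$ at $\hat\alpha=1$. The residue kills this image, because $N(w_\alpha)N(w_\alpha)=1$. This proves \eqref{eq:rel}.

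Now start from $\Psi'=1$ and apply \eqref{eq:rel} along the reduced word of $w\in W^M$. We get $\ell_w(n)=\Psi_w(\lambda(s))f_s$. The word crosses only weights of $\hu$, so $\Psi_w$ is holomorphic at $\theta_0$ when $f$ is admissible. Lemma \ref{lem:crit} now gives (1).

\subsection{Finite Places: Surjectivity}
Let $w\in W^M$. Choose a standard section $f$ supported on the open union of the cells $Pu^{-1}B$ with $u\succeq w$. Then $M(u)f(1)=0$ for $u\prec w$. The value $M(w)f(1)$ is the integral of a compactly supported function, and we may choose $f$ so that it is non-zero at $s_0$. By (N1), $N(w,\theta(s))$ equals $t^{c(w)}M(w,\theta(s))$ up to a unit of $\cO$. By Lemma \ref{lem:crit}, the elements $n(f)(1)$ obtained in this way form a basis of $\sH$. This proves (2).

\subsection{Archimedean Places}
Let $W_0$ be the stabilizer of $\theta_0$. For $r\in W_0$, the operator $N(r,\chi|\cdot|^\lambda)$ acts on $\tau$ by a unit germ $N_r(\lambda)$. The map $r\mapsto\xi(r)=N_r(\lambda_0)$ is a character. By (N2) it is trivial on the Weyl group of $G_0^\circ$, so it is a character of $\pi_0(G_0)$.

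The germ $\gamma=\sum_r\xi(r)^{-1}N_r$ is a unit, and $\gamma(r\lambda)N_r(\lambda)=\xi(r)\gamma(\lambda)$. Hence, on $\tau$,
\[
N(wr,\chi|\cdot|^\lambda)=\xi(r)\cdot\gamma(\lambda)\cdot\frac{N(w,\chi|\cdot|^{r\lambda})}{\gamma(r\lambda)} .
\]
Fix $w$ and let $r$ vary. The first factor is a locally constant function on $\cB^{w\theta_0}$ which transforms by a character of $\pi_0(G_0)$. The second is a unit of $\cO$. The third is an invertible germ evaluated at $wr\lambda$. This gives the formula in (3), and $\eta_\tau=1$ if $\xi=1$.

Finally, take $\tau$ in the generic summand of the unitary representation $I_B(\chi)$. By our normalization, $N_r(0)=1$. For $0\le a\le1$, the number $N_r(a\lambda_0)$ is a root of unity depending continuously on $a$. So $\xi=1$.

\subsection{Finite Places: Decomposition}
Let $J$ be the normalized Jacquet functor along $B$. Evaluation at $1$ gives a map $j:J(\Pi)\to H^*(\cB_e)$. The relations \eqref{eq:rel} commute with $\spe$ and with $S$, so they hold for every $\xi\in\Pi$ in place of $n$. We draw two conclusions.

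\emph{For each subrepresentation $\pi\subset\Pi$, the space $j(J(\pi))$ is $\cH$-stable.} It is stable under $T(k)$, hence under the projections and the Chern classes. For $\xi\in\pi$, the element $\partial_\alpha(\xi(1))=(\Psi\xi)(1)$ is a finite sum $\sum p_i\,\xi(k_i)$, with germs $p_i$ and elements $k_i\in K$. So it lies in $j(J(\pi))$.

\emph{The map $j$ is injective.} Suppose that $\xi(1)=0$. Applying \eqref{eq:rel} along a reduced word of $w\in W$ gives $(\Psi_{w,y}\xi^y)(1)=0$ for all $y$ and $w$. Here $\Psi_{w,y}$ is holomorphic. By \eqref{eq:Psi} and (N1), it is a unit times $M(w)$ plus a meromorphic combination of the $M(u)$ with $u<w$. Filter the family of principal series near $y$ by support on Bruhat cells. By the geometric lemma \cite{BZ}, its Jacquet module is free over the ring of germs. The graded piece indexed by $w$ has rank one, and is trivialized by $M(w)$ followed by evaluation at $1$. So the functionals $(\Psi_{w,y}\,\cdot\,)(1)$ form a basis of the dual module. Tensoring with $H^*(\cB^y_e)$, we see that $\xi$ has image $0$ in $J(\mathbb I)$, and hence in $J(\Pi)$.

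By Lemma \ref{lem:open}(3), $H^*(\cB_e)=\bigoplus_\eta\eta\otimes L_\eta$, where the non-zero $L_\eta$ are inequivalent simple $\cH$-modules. The functor $J$ is exact and kills no non-zero subquotient of a principal series. It follows that each $\pi(\eta)=\Hom_S(\eta,\Pi)$ is irreducible or zero, with Jacquet module $L_\eta$ in the first case. An isomorphism $\pi(\eta)\cong\pi(\eta')\neq0$ with $\eta\ne\eta'$ would have a graph, giving an $\cH$-stable graph in $L_\eta\oplus L_{\eta'}$. This is impossible.

By (2) and Lemma \ref{lem:open}(2), $j$ maps the Jacquet module of the image of $\rho$ onto $H^*(\cB_e)^{S_P}$. So this image is $\Pi^{S_P}$. By Lemma \ref{lem:open}(1), $H^0(\cB^x_e)=\C[S/S_P]$. So $\pi(\eta)\neq0$ exactly when $\eta^{S_P}\ne0$.

The kernel of $\ev$ on $\Pi^{S_P}$ corresponds under $j$ to a submodule $\bigoplus_\eta\eta'\otimes L_\eta$, with subspaces $\eta'\subset\eta^{S_P}$, all of whose elements vanish at $x_0$. In $\C[S/S_P]=\bigoplus_\eta\eta\otimes(\eta^\vee)^{S_P}$, evaluation at $x_0$ is the natural pairing. It is perfect on the $S_P$-invariants. So every $\eta'$ is zero, and (4) is proved. \qed

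\section{The Order of the Poles}\label{sec:poles}

We return to $k=F$. Fix $e\in Y\cap O$ close to $e_M$; this can be arranged by the action of $\TT$. Since $Y\subset Y_v$, the maps $\rho_v$ are defined with this $e$. Classes on the local varieties are restricted to the global ones without comment. We write $\eu$ for the equivariant Euler class, which at a fixed point is the product of the weights.

\subsection{Zeros of $L$-functions}
The image of $\cW_F$ in $\operatorname{Aut}\hg$ has an abelian normal subgroup whose quotient embeds in the symmetric group on three letters. So every irreducible $\sigma\subset\hg$ is monomial, and $L(\,\cdot\,,\sigma)$ is a Hecke $L$-function. Its only real poles are simple poles at $0$ and $1$ when $\sigma$ is trivial, and its real zeros lie in $(0,1)$. For $0<a<1$ put
\[
m(\sigma,a)=\ord_aL(\,\cdot\,,\sigma),\qquad\mathsf L_a=\bigoplus_{\sigma\subset\hg}(\sigma^\vee)^{\oplus m(\sigma,a)},
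\]
the sum being over isomorphism classes. Define
\[
Q=\bigoplus_{0<a<1}(\hg[a]\otimes\mathsf L_a)^{\cW_F},\qquad z=\sum_{0<a<1}\ord_aL(\,\cdot\,,\sigma[a]).
\]
Let $Q_\fb$, $Q^+$ and $Q^-$ be the subspaces of $Q$ obtained by replacing $\hg$ with $\fb$, $\hu$ and $\bu$. Then $Q=Q^+\oplus Q^-$.

The functional equation gives $m(\sigma,a)=m(\sigma^\vee,1-a)$. If $\sigma$ is orthogonal, its root number is $1$ by \cite{FQ,Del76}, so $m(\sigma,1/2)$ is even. Hence $\bigoplus_a\mathsf L_a$ has an invariant symplectic form $\langle\ ,\ \rangle$ pairing $\mathsf L_a$ with $\mathsf L_{1-a}$. For $X\in V$, the formula
\[
q_X(u\otimes l,u'\otimes l')=\kappa(X,[u,u'])\,\langle l,l'\rangle
\]
defines a symmetric form on $Q$. If $X\in\fb$, then $Q_\fb$ is isotropic for $q_X$.

The class in the next lemma is a square-root Euler class, in the sense of \cite{EG}.

\begin{Lem}\label{lem:eps}
There is a class $\varepsilon\in\sH$ with $\varepsilon_w=\eu(Q^+)/\eu(Q_{\fb_w})$.
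\end{Lem}
\begin{proof}
The form $q_{e_M}$ is $\TT$-invariant and pairs $Q^+$ with $Q^-$. By \eqref{eq:lef}, its radical lies in $Q^+$ and has dimension $z$. So its rank is $2\dim Q^-$. Choose a real subspace $D\subset Q$ of real dimension $2\dim Q^-$, stable under the unit circle of $\TT$, on which $\Real q_{e_M}$ is negative definite.

Every isotropic subspace embeds in $Q/D$, and $Q^+\to Q/D$ is an isomorphism, which we use to orient $Q/D$. Then $\mathcal K=Q/(D+Q_\fb)$ is an oriented equivariant real vector bundle on $\cB_{e_M}$. Take $\varepsilon=\eu(\mathcal K)$.
\end{proof}

The subspace $D$ remains negative for $\Real q_X$ when $X$ is near $e_M$. Hence $\spe(\varepsilon)$ is the Euler class of the bundle $Q/(D+Q_\fb)$ on $\cB_e$.

\subsection{The Leading Coefficient}

\begin{Prop}\label{prop:lead}
Let $f=\otimes f_v$ be admissible. Then $t^d\Eis_{CT}(f,s,g)$ is holomorphic at $s_0$, and its value there is
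\begin{equation}\label{eq:lead}
C\sum_{y\in W\theta_0}\ \int_{\cB^y_e}u_y\cdot\spe(\varepsilon)\cdot\prod_v\rho_v(f_v)(g_v).
\end{equation}
Here the constant $C\ne0$ and the unit germs $u_y$ do not depend on $f$ or $g$.
\end{Prop}
\begin{proof}
Let $w\theta_0=y$, and let $\lambda$ be near $\lambda_0$. The function $\Lambda(w(\chi|\cdot|^\lambda))$ is the product of the $L(1+\beta(\lambda),\hg_\beta)$ over the weights $\beta$ of the nilradical of $\fb_w$. The poles at $1$ come from $\fg_0$, and the poles at $0$ come from $V$. By the functional equation, the zeros of the factor $\beta$ are counted by the weight $-\beta$ of $Q$. Therefore
\[
\Lambda\bigl(w(\chi|\cdot|^\lambda)\bigr)=u_y(w\lambda)\,\frac{\eu(Q/Q_{\fb_w})}{\eu(\fg_0/\fg_0\cap\fb_w)\,\eu(V_{\fb_w})},
\]
where the weights are evaluated at $\lambda-\lambda_0$, and $u_y$ is a unit germ depending only on $y$.

For $w\in W^M$ the factors coming from $\hm$ are independent of $w$. They cancel in the ratio in \eqref{eq:global}, which on the line $\lambda(s)$ becomes
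\[
\frac{\Lambda(w\theta(s))}{\Lambda(\theta(s))}=\frac{u_y(w\lambda(s))}{u_{\theta_0}(\lambda(s))}\cdot\varepsilon_w\cdot\frac{\vir_w}{\vir_1},\qquad\vir_w=\frac{\eu(V/V_{\fb_w})}{\eu(\fg_0/\fg_0\cap\fb_w)} .
\]
The denominator $\vir_1$ is a non-zero multiple of $t^{\dim\fu_1-\dim\fu_0}=t^d$. So, up to a unit of $\cO$,
\[
t^d\,\Eis_{CT}(f,s,g)=\sum_{w\in W^M}\vir_w\,\xi_w,\qquad\xi=u\cdot\varepsilon\cdot\prod_vn(f_v)(g_v),
\]
where $u$ is the class equal to $u_y$ on $\cB^y$. Almost all the factors in the product are $1$. By Theorem \ref{thm:local}(1) and Lemma \ref{lem:eps}, $\xi$ lies in the ring $\sH$.

The variety $\cB_{e_M}$ is the zero locus of the section $e_M$ of the bundle $V/V_\fb$ on $\cB$. By the localization formula, $\sum\vir_w\xi_w$ is the pairing of $\xi$ with the localized Euler class of this section. So it lies in $\cO$. In ordinary homology, the localized Euler class and $[\cB_e]$ are the refined fibers of $\widetilde Y\to Y$ over $e_M$ and $e$. They are therefore homologous in $\widetilde Y$, and the value at $t=0$ is $\int_{\cB_e}\spe(\xi)$.
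\end{proof}

Let $a\in T(\A)$ have logarithm $H$. Replacing $g$ by $ag$ multiplies the $y$-th integrand of \eqref{eq:lead} by
\begin{equation}\label{eq:log}
\delta_B^{1/2}(a)\,y(a)\,\exp c_1(H),
\end{equation}
where $c_1(H)\in H^2(\cB^y)$ is linear in $H$. For $H$ regular and dominant, this class is ample up to sign.

\subsection{Summary}

\begin{Thm}\label{thm:poles}
Let $s_0>0$, and define $d$ and $d_0$ by \eqref{eq:d}.
\begin{enumerate}
\item For every admissible section $f$, the series $\Eis(f,s,g)$ has a pole of order at most $d$ at $s_0$. If $d=d_0+1$, the coefficient of $(s-s_0)^{-d}$ is square-integrable.
\item Assume that $L(a,\hg[a])\neq0$ for all $0<a<1$. This holds, for instance, if all degrees are integers. Then the order $d$ is attained. The exponents of the leading coefficients of admissible sections are exactly the $y$ with $\cB^y_e\ne\emptyset$. These coefficients are all square-integrable if and only if $d=d_0+1$.
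\end{enumerate}
\end{Thm}
\begin{proof}
Part (1) follows from Proposition \ref{prop:lead} and Lemma \ref{lem:dist}.

In (2) we have $Q=0$, so $\varepsilon=1$. At each finite place choose $f_v$ with $n(f_v)(1)=1$. This is possible by Theorem \ref{thm:local}(2), and the spherical vector will do for almost all $v$. At each Archimedean place choose a non-zero $f_v$ in a lowest $K_v$-type with $\eta_\tau=1$.

Suppose that $\cB^y_e\neq\emptyset$. For a suitable $g\in K_\infty$, the degree zero part of the $y$-th integrand is a non-zero constant. By \eqref{eq:log}, the $y$-th term at $ag$ is $\delta_B^{1/2}(a)y(a)$ times a polynomial in $H$. Its leading part is a non-zero multiple of $\int_{\cB_e^y}c_1(H)^{\dim\cB^y_e}$, which does not vanish identically. So $y$ is an exponent. This applies to $y=x$, so the order $d$ is attained. The last claim follows from Lemma \ref{lem:dist}.
\end{proof}

\section{Square Integrable Residues}\label{sec:L2}

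Throughout this section $d=d_0+1$. By Lemma \ref{lem:dist}, $\lambda_0=-h/2$, and $S$ is the finite centralizer of $\psi$. By $\mathfrak{sl}_2$-theory, $\ad e$ maps $\hg[0]$ onto $\hg[-1]$. So $e$ lies in the open orbit $O_v$ for every $v$. Thus $S_v$ and $S_{P,v}$ are defined, $S_v$ is the component group of the centralizer of $\psi_v$, and there are natural maps $S\to S_v$.

Fix lowest $K_v$-types $\tau_v$ at the Archimedean places, and put $\tau=\otimes\tau_v$. Let
\[
\Res^\tau(s_0,\chi)=\Bigl\{\lim_{s\to s_0}(s-s_0)^d\,\Eis(f,s,\cdot)\ \Big|\ f\text{ is }\tau\text{-isotypic under }K_\infty\Bigr\}.
\]
This is a $K_\infty\times G(\A_f)$-module of square-integrable forms. In each irreducible summand of the representation that it generates, the component at an Archimedean $v$ is the unique constituent of $I_{B,v}(\theta_0)$ containing $\tau_v$.

\subsection{The Sign Character}
All degrees lie in $\frac12\Z$, and $\ad e:\hg[1/2]\to\hg[-1/2]$ is bijective. So $q_e$ is non-degenerate, and $S$ acts on $Q$ by isometries. Put $\epsilon_\psi(g)=\det(g\mid Q)$.

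Consider the spaces $\Hom_{\cW_F}(\sigma,\hg[1/2])$. Those of $\sigma$ and $\sigma^\vee$ are dual to each other. The space is symplectic if $\sigma$ is orthogonal, and orthogonal if $\sigma$ is symplectic. Hence
\begin{equation}\label{eq:arthur}
\epsilon_\psi(g)=\prod_\sigma\det\bigl(g\mid\Hom_{\cW_F}(\sigma,\hg[1/2])\bigr),
\end{equation}
where $\sigma$ runs over the irreducible symplectic representations with root number $-1$. This is the sign character of \cite{Art}. It is trivial if $G$ is split.

\begin{Lem}\label{lem:sign}
If $z>0$, then $\spe(\varepsilon)=0$. If $z=0$, then $S$ acts on $\spe(\varepsilon)$ by $\epsilon_\psi$, and on $\cB^x_e$ this class is a locally constant function with values $\pm1$.
\end{Lem}
\begin{proof}
If $z>0$, then $q_e$ has larger rank than $q_{e_M}$. So $D$ lies in a larger subspace $D'$ which is negative for $\Real q_e$. Then $D'/D$ is a non-zero trivial subbundle of $Q/(D+Q_\fb)$ on $\cB_e$, and the Euler class vanishes.

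If $z=0$, then $D$ is a maximal negative subspace for $\Real q_e$. Such subspaces form a connected set, and one of them is $S$-stable, so we may assume that $D$ is $S$-stable. As $Q=D\oplus iD$, an element $g\in S$ changes the orientation of $Q/D$ by $\det(g\mid Q)$. On $\cB^x_e$ we have $\dim Q_\fb=\dim Q^-=\dim Q^+$, so the bundle has rank zero there.
\end{proof}

\subsection{The Kernel of the Residue Map}
Assume that $z=0$. For finite $v$, let $\Pi_v$ be as in Theorem \ref{thm:local}(4). For Archimedean $v$, let $\Pi_v$ be the image under $\rho_v$ of the $\tau_v$-part of $I_v(\chi,s_0)$. By Theorem \ref{thm:local}(3), this is a copy of $\tau_v$ on which $S_v$ acts by $\eta_{\tau_v}$, and $\ev$ is injective on it. It is fixed by $S_{P,v}$, by Lemma \ref{lem:open}(2).

For almost all $v$, the image of the spherical vector lies in $\pi_v(\mathbf 1)$. So we may form the restricted tensor product $\Pi=\otimes'\Pi_v$. Let $p$ be the projection of $\Pi$ onto the invariants of $\prod_vS_{P,v}$. Let $q$ be the projection onto the subspace on which $S$, acting diagonally, acts by $\epsilon_\psi$. The image of $\rho=\otimes\rho_v$ is $p\Pi$.

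\begin{Prop}\label{prop:kernel}
The coefficient of $(s-s_0)^{-d}$ in $\Eis(f,s,\cdot)$ vanishes if and only if $q\rho(f)=0$.
\end{Prop}
\begin{proof}
The expression \eqref{eq:lead} makes sense with any $\xi\in\Pi$ in place of $\rho(f)$; call it $R(\xi)$. The classes $u_y$ and $[\cB^y_e]$ are $S$-invariant. By Lemma \ref{lem:sign}, $R(g\xi)=\epsilon_\psi(g)R(\xi)$ for $g\in S$. Thus $R(\xi)=R(q\xi)$, which proves one implication.

Conversely, let $\xi=\rho(f)$ and suppose that $R(\xi)=0$. Take the term $y=x$, and use \eqref{eq:log} to extract the part of degree $\dim\cB^x_e$ in $H$. Only the degree zero part of the integrand contributes. The components of $\cB^x_e$ are permuted transitively by $S$, so they all have the same degree with respect to $c_1(H)$. We obtain
\[
\sum_{g\in S}\epsilon_\psi(g)\,\ev(g\xi)=0,\qquad\text{that is,}\qquad\ev(q\xi)=0,
\]
where $\ev=\otimes\ev_v$. By Lemma \ref{lem:open}(1), $\ev=\ev\circ p$. By Theorem \ref{thm:local}, $\ev$ is injective on $p\Pi$. Hence $pq\xi=0$.

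The maps $p$ and $q$ are averages over finite groups, so they are orthogonal projections for an invariant inner product. Since $p\xi=\xi$, we get $\|q\xi\|^2=\langle pq\xi,\xi\rangle=0$.
\end{proof}

\subsection{Summary}
Let $\eta=(\eta_v)$ run over the families of irreducible representations of the groups $S_v$ such that $\eta_v^{S_{P,v}}\neq0$ for all $v$, $\eta_v$ is trivial for almost all $v$, and $\eta_v=\eta_{\tau_v}$ for Archimedean $v$. The representations $\pi_\eta=\bigotimes'_{v<\infty}\pi_v(\eta_v)$ of $G(\A_f)$ are irreducible and pairwise inequivalent. Proposition \ref{prop:lead}, Lemma \ref{lem:sign} and Proposition \ref{prop:kernel} prove the following.

\begin{Thm}\label{thm:main}
Let $s_0>0$ and $d=d_0+1$.
\begin{enumerate}
\item If $L(1/2,\sigma_{j,l})=0$ for some $(j,l)$ with $js_0-l/2=1/2$, then $\Res^\tau(s_0,\chi)=0$.
\item Otherwise
\[
\Res^\tau(s_0,\chi)\cong\tau\otimes\bigoplus_\eta\pi_\eta^{\oplus m(\eta)},\qquad
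m(\eta)=\dim\Bigl(\sum_{g\in S}\epsilon_\psi(g)\,g\Bigr)\Bigl(\bigotimes_v\eta_v^{S_{P,v}}\Bigr),
\]
where $S$ acts diagonally on $\bigotimes_v\eta_v$ and $\epsilon_\psi$ is given by \eqref{eq:arthur}.
\end{enumerate}
\end{Thm}

\begin{Remark}
We always have $m(\eta)\le\dim\Hom_S(\epsilon_\psi,\otimes\eta_v)$, which is the number in Arthur's multiplicity formula. If all the $\eta_v$ are characters, then equality holds, and $\pi_\eta$ occurs exactly when $\prod\eta_v=\epsilon_\psi$ on $S$. We have not compared the $\pi_v(\eta_v)$ with other constructions of local Arthur packets.
\end{Remark}

\section{Quasi-Split Forms of $Spin_8$}\label{sec:D4}

Let $G=H_E$, where $E$ is an \'etale cubic algebra, and let $P$ be the Heisenberg parabolic subgroup. Let $\rho_E$ be the permutation representation attached to $E$, with one trivial summand removed. The non-zero terms of \eqref{eq:strings} are
\[
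\sigma_{1,3}=\chi,\qquad\sigma_{1,1}=\chi\otimes\rho_E,\qquad\sigma_{2,0}=\chi^2 .
\]
All degrees in $\hu$ exceed $-3/2$, so every section is admissible. We have $d>0$ only for $s_0\in\{1/2,3/2,5/2\}$, and there all degrees are integers. Thus Theorem \ref{thm:poles} recovers the orders of the poles and the square-integrable cases found in \cite{Seg18}.

The counting conditions arise for $s_0=1/2$ and $\chi^2=1$. Here $d=1$ and $d_0$ is the multiplicity of $\chi$ in $\rho_E$. Assume that $d_0=0$. By \cite[Theorem 4.1]{Seg19} and its proof, each irreducible quotient of $I_v(\chi,1/2)$ at an Archimedean place is spherical or a Langlands quotient of the principal series. So it contains a lowest $K_v$-type. As the residue is semi-simple, Theorem \ref{thm:main} describes all of it.

Both locally and globally, $Y$ is the line through $e_M$ in the direction of the lowest root, on which $\TT$ acts with weight $-2$. So $S_P$ is generated by $\zeta=\varpi(-1)$. The element $e$ is subregular in the subalgebra of type $G_2$ fixed by the diagram automorphisms. By \cite[Section 3]{GS}, the centralizer of its $SL_2$ in $\hat G$ has two components, and the identity component is
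\[
C=\{(a,b,c)\in(\C^\times)^3\mid abc=1\},
\]
on which the diagram automorphisms permute the coordinates. Since $e$ is regular in the fixed subalgebra of $\zeta$, the element $\zeta$ inverts $C$.

Over $k=F$ or $F_v$, it follows that $S=\pi_0(C^{\cW_k})\rtimes\langle\zeta\rangle$. Here $\cW_k$ permutes the coordinates according to $E$ and inverts them according to $\chi$. Below, $K$ is a quadratic field extension of $k$ with character $\chi_K$. We find
\[
\pi_0(C^{\cW_k})=
\begin{cases}
\Z/3&\text{if $E\otimes k$ is a field and $\chi=1$ over $k$},\\
\Z/2&\text{if $E\otimes k=k\times K$ and $\chi\neq1,\chi_K$ over $k$},\\
(\Z/2)^2&\text{if $E\otimes k=k^3$ and $\chi\ne1$ over $k$},\\
1&\text{otherwise.}
\end{cases}
\]
In the first case, the representations $\eta$ with a $\zeta$-fixed vector are the trivial one and the two-dimensional one. In the other cases they are the characters of $\pi_0(C^{\cW_k})$.

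\begin{Cor}\label{cor:D4}
In this setting $m(\eta)\le1$, and $m(\eta)=1$ exactly in the following cases.
\begin{enumerate}
\item $E$ is a field, $\chi=1$, and the number of places with $\eta_v\neq1$ is not $1$.
\item $E$ is a field and $\chi\neq1$, with no condition on $\eta$.
\item $E=F\times K$ with $K$ a field, and the number of places where $\eta_v$ is non-trivial on $C^{\cW_F}=\Z/2$ is even.
\item $E=F^3$, and $n_1\equiv n_2\equiv n_3\pmod2$. Here $n_i$ is the number of places where $\eta_v$ is the $i$-th non-trivial character of $(\Z/2)^2$.
\end{enumerate}
\end{Cor}
\begin{proof}
Each $\eta_v^{S_{P,v}}$ is a line, and $\epsilon_\psi=1$. In (1), let $u$ be a $\zeta$-fixed unit vector in the two-dimensional representation. If there are $n$ non-trivial components, the squared norm of the average of $u^{\otimes n}$ over $S$ is $\frac13\bigl(1+2(-\frac12)^n\bigr)$. This vanishes only for $n=1$. In (2) we have $S=S_P$. In (3) and (4) the condition is that $\prod\eta_v$ be trivial on $C^{\cW_F}$.
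\end{proof}

\begin{Remark}\label{rem:parity}
Parts (1)--(3) are due to Segal. In case (4), the arXiv version of \cite{Seg19} states the weaker condition $n_1n_2\equiv n_1n_3\equiv n_2n_3\pmod2$; we have not compared it with the journal version. That condition allows both $(0,0,0)$ and $(1,0,0)$, whereas by (4) two constituents never differ at exactly one place. Condition (4) can also be checked directly from the constant term in \cite{Seg19}. Each of the three classes of Weyl elements there contributes the factor
\[
1+(-1)^{n_1+n_2}+(-1)^{n_1+n_3}+(-1)^{n_2+n_3},
\]
which is non-zero only when the three parities agree.
\end{Remark}

\end{document}
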